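# Piecewise linear isometric embeddings in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a piecewise linear Nash–Kuiper theorem for closed flat, spherical and hyperbolic manifolds, in every dimension and every positive codimension. In particular, every flat $n$-torus is a polyhedral hypersurface of $\mathbb R^{n+1}$. We also prove that every compact $n$-dimensional polyhedron has a piecewise linear isometric embedding in dimension $2n+1$. This is optimal, and the previous bound was $3n$.

## 1. Introduction

Let $X^N$ be $\mathbb R^N$, $\mathbb S^N$ or $\mathbb H^N$, with curvature $\kappa$. A *polyhedron* is a finite simplicial complex made of nondegenerate geodesic simplices of curvature $\kappa$, glued isometrically. A closed manifold of constant curvature $\kappa$ becomes a polyhedron once it is geodesically triangulated.

A continuous map $P\to X^N$ is an *origami map*, or piecewise linear (PL) isometry, if it sends each simplex of some finite geodesic subdivision isometrically onto a geodesic simplex. It is an *embedding* if it is injective, and an *immersion* if it is locally injective.

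### Previous results

- Burago and Zalgaller [BZ] proved the PL Nash–Kuiper theorem for Euclidean polyhedral surfaces in $\mathbb R^3$. Saucan [Sa] explains why their method does not extend to dimensions $n\ge3$.
- Zalgaller [Za], in low dimensions, and Krat [Kr], in general, proved that every Euclidean $n$-polyhedron has an origami map to $\mathbb R^n$. These maps are generally far from injective.
- Minemyer [Mi] obtained origami embeddings of Euclidean $n$-polyhedra in $\mathbb R^{3n}$, and named $2n+1$ as the ultimate goal. He reached $2n+1$ only with maps that are not PL. For $\kappa\ne0$, his PL embeddings go into products of two model spaces.
- Schwartz [Sc] constructed an eight-vertex flat torus in $\mathbb R^3$. Zou [Zo] constructed a hyperbolic origami surface of genus two in $\mathbb H^3$, and Rajwani [Ra] one of each genus at least two. The last two constructions do not prescribe the hyperbolic metric.

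### New results

**Theorem A.** *Let $M$ be a closed $n$-manifold of constant curvature $\kappa$, and let $N>n$. Every strictly short smooth embedding (immersion) $M\to X^N$ is a uniform limit of origami embeddings (immersions).*

Any smooth embedding or immersion in $\mathbb R^N$ can be shrunk to a strictly short one in $X^N$. So Theorem A has these consequences.

- Every flat $n$-torus has an origami embedding in $\mathbb R^{n+1}$. To my knowledge this was open for every $n\geq 3$.
- Every closed orientable hyperbolic surface has an origami embedding in $\mathbb H^3$.
- Every closed orientable hyperbolic $3$-manifold has an origami immersion in $\mathbb H^4$ and an origami embedding in $\mathbb H^5$.

**Theorem B.** *Let $P$ be a polyhedron of dimension $n\ge1$.*

1. *$P$ has an origami embedding in $X^{2n+1}$.*
2. *If the underlying complex has a PL embedding in $\mathbb R^m$ with $m>n$, then $P$ has an origami embedding in $X^{m+1}$.*

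Part 1 is optimal, because the van Kampen–Flores complexes do not embed in dimension $2n$. Part 2 realizes, for example, every polyhedral metric on the standard PL $n$-sphere in $X^{n+2}$.

I do not know whether the extra dimension in part 2 can always be removed. Unlike Minemyer's theorem, Theorem B treats only compact polyhedra and does not assert approximation of short maps.

### Method

We follow the plan of Schwartz and Zou. First find a robustly embedded, almost isometric candidate. Then correct it to an exact solution by a change that cannot create self-intersections.

They certify the correction for one triangulation by computing a Jacobian. We prove a correction theorem, Theorem C, whose tolerance depends only on the dimensions. A fixed triangulation usually has too many edges when $n\ge3$, so we build the subdivision together with the map, by repeated coning. Coning constructions of origami maps go back to Zalgaller, Brehm [Br] and Krat. The new point is to control them well enough to preserve injectivity.

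## 2. The correction theorem

Realize $P$ as a subcomplex of a standard simplex. For $\kappa\ne0$, parametrize each geodesic simplex by central projection from the affine simplex spanned by its vertices in the sphere or hyperboloid model. As in the Klein model, straight segments are then geodesics. The metric $g$ of a simplex $\sigma$ extends to a neighborhood of $\sigma$ in its affine hull $\operatorname{aff}\sigma$.

We use the following extension principle freely. A continuous function on a union of faces of a manifold with corners, smooth on each face, has a smooth extension. This follows from inclusion–exclusion in corner charts and a partition of unity.

A *candidate* is a locally bi-Lipschitz map $F:P\to X^N$ together with a subbundle $E\subset F^*TX^N$ of rank $c\ge1$. Both must be smooth on each simplex, and
$$E_s\perp dF(T_s\sigma)\qquad\text{whenever }s\in\sigma .$$

**Theorem C.** *Given $n<N$, there is $\lambda_0<1$, and for each $\lambda\in(\lambda_0,1)$ there is $\eta>0$, with the following property. Let $\dim P=n$, and let $F:P\to X^N$ be a candidate with*
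$$|F^*g_X-\lambda^2g|\le\eta g$$
*on every simplex. Then $F$ is a uniform limit of origami immersions. If $F$ is injective, they can be taken to be embeddings.*

The proof occupies the rest of this section and Sections 3 and 4.

### Configuration spaces

Extend $F$ and $E$ smoothly to a neighborhood of $P$. Let $V_\sigma$ be the manifold of triples
$$z=(p,s,w),\qquad p,s\in\operatorname{aff}\sigma,\quad w\in E_s,$$
close to the diagonal $\{(s,s,0):s\in\sigma\}$. Thus $V_\tau\subset V_\sigma$ when $\tau\subset\sigma$. The triple $z$ represents a source point $p$ with proposed image $q=\exp_{F(s)}w$. For nearby $z,z'$, put
$$D(z,z')=d(p,p')^2-d(q,q')^2.$$
Call $z$ and $z'$ *linked* if $D(z,z')=0$. We want a triangulation in which adjacent vertices are linked.

Let $\mu=\sqrt{1-\lambda^2}$. To a tangent vector $(\dot p,\dot s,\dot w)$ assign
$$a=\frac{\dot p-\lambda^2\dot s}{\mu},\qquad b=\frac{\lambda(\dot s-\dot p)}{\mu},\qquad x=a+b.$$
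Then $|a|^2-|b|^2=|\dot p|^2-\lambda^2|\dot s|^2$, and
$$\mu\dot p=x-(1-\lambda)b,\qquad \mu\dot s=x+(\lambda^{-1}-1)b. \tag{1}$$

Let $T_\sigma$ be the tangent space of $\sigma$. The coordinates $(a,b,\dot w)$ identify the tangent space of $V_\sigma$ with $\mathbb V_\sigma=T_\sigma\oplus T_\sigma\oplus E_s$. On it define
$$\|v\|^2=|a|^2+|b|^2+|\dot w|^2,\qquad Q(v)=|a|^2-|b|^2-|\dot w|^2.$$
The symbols $\langle\ ,\ \rangle$ and $\perp$, and the words *null* and *isotropic*, refer to $Q$. Unit vectors, orthonormal bases and distances refer to $\|\cdot\|$. This linear model does not depend on $\lambda$. For $\tau\subset\sigma$, let
$$H_{\tau\sigma}=\{(a,0,0):a\in T_\sigma\text{ is }g\text{-orthogonal to }T_\tau\}.$$

**Lemma 1.** *(i) On a subspace of dimension $\dim\sigma$ where $Q\ge0$, the map $a$ is invertible, and $\det x$ is zero or has the sign of $\det a$.*

*(ii) If $x(v)=0$, then $Q(v)=-|\dot w|^2$. In particular $U=\{x=0,\ \dot w=0\}$ is isotropic.*

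*Proof.* In (i), $|a|\ge|b|$ and $2|a|^2\ge\|v\|^2$. So $a+tb$ is invertible for $0\le t<1$. Part (ii) is immediate. ∎

### Conventions

A constant is *universal* if it depends only on $n$ and $N$. Constants in $O(\cdot)$ are universal.

The construction uses finitely many length scales, chosen successively. We write $o(1)$ for a quantity that can be made smaller than any prescribed number in two steps:

1. Take $\eta$ small, in terms of that number and $n,N,\lambda$ only.
2. Take each scale small, in terms of $F$ and all earlier choices.

Nearby tangent spaces are identified using local trivializations of $E$, at a cost of $o(1)$. Since $E$ is normal to $F$, Taylor's formula gives, at the scales used,
$$D(z,z')=Q(z-z')+o(1)\|z-z'\|^2,\qquad d_zD=2\langle z-z',\cdot\rangle+o(1)\|z-z'\|. \tag{2}$$

We often pass from exact linear algebra to uniform estimates by compactness. In each case the data range over a compact set determined by universal constants. Data that satisfy closed conditions up to $o(1)$ then lie within $o(1)$ of data that satisfy them exactly.

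## 3. Repeated coning

We replace the diagonal by a union of cones with null generators. These cones meet along creases of one dimension less. We repeat the construction on the creases, keeping all earlier links. After $n+1$ rounds, only simplices with pairwise linked vertices remain.

A *system of depth $r$* consists of:

- finite index sets $Z_1,\dots,Z_r$, with an *apex* $z_j\in\bigcup V_\sigma$ for each index $j$;
- closed sets $P=\Sigma_0\supset\dots\supset\Sigma_r$, where $\Sigma_{l-1}$ is covered by closed subsets $R_j$, $j\in Z_l$, and $\Sigma_l$ is the set of points in at least two of them;
- a continuous map $y:\Sigma_r\to\bigcup V_\sigma$.

The distances from $y(s)$ to $(s,s,0)$, and to $z_j$ when $s\in R_j$, will tend to zero with the scales.

The *cells* are the nonempty sets
$$C=C(\sigma;J)=\sigma\cap\bigcap_{j\in J}R_j,\qquad J=J_1\sqcup\dots\sqcup J_r,\quad J_l\subset Z_l,\quad |J_l|\ge2.$$
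They need not be connected or contractible. The *faces* of $C$ are obtained by decreasing $\sigma$ or increasing $J$. Put
$$M_C=\{z\in V_\sigma:D(z,z_j)=0\text{ for all }j\in J\}.$$
For $s\in C$, let $u_j$ be the unit vector from $z_j$ to $y(s)$.

A cell is *principal* if every $|J_l|=2$. A *flag* of a principal cell is a choice of $j_l\in J_l$ for each $l$. An orientation of $\sigma$ and a flag orient $C$ inductively: intersect the preceding cell with $R_{j_l}$ and take the boundary orientation, with the outward vector first.

We require the following properties, for a universal $\theta=\theta_r>0$.

**(S1)** $C$ is a compact manifold with corners of dimension $\dim\sigma-\sum(|J_l|-1)$, whose boundary is stratified by its proper faces. The map $y|_C$ is a smooth immersion. The intersections of cells of depth $l-1$ with the sets $R_j$, $j\in Z_l$, are also manifolds with corners.

**(S2)** The apexes indexed by $J$ lie in $V_\sigma$, and those from different $J_l$ are linked. We have $y(C)\subset M_C$, and the equations of $M_C$ have independent differentials along $y(C)$. Also $\langle u_i,u_j\rangle=o(1)$ if $i=j$ or if $i,j$ belong to different $J_l$.

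**(S3)** Let $A_C^+=dy(TC)$, and let $A_C^-$ be its orthogonal complement in $TM_C$. Then $\pm Q\ge\theta\|\cdot\|^2$ on $A_C^\pm$.

**(S4)** At points of a face $\tau$ of $\sigma$, the space $A_C^+$ is within $o(1)$ of $A^+_{C\cap\tau}\oplus H_{\tau\sigma}$.

**(S5)** If $C$ is principal with a flag, and $v_1,\dots,v_d$ is a positive orthonormal basis of $A_C^+$, then
$$\det\big(x(u_{j_1}),\dots,x(u_{j_r}),x(v_1),\dots,x(v_d)\big)\ge\theta.$$
When $d=0$, the determinant is multiplied by the sign that orients the point.

Counting dimensions gives
$$\dim A_C^-=\dim\sigma+c-r>\dim C. \tag{3}$$

**Proposition 2.** *Systems of depths $0,1,\dots,n+1$ exist, each retaining the apexes and sets $R_j$ of the preceding one.*

At depth zero take $y(s)=(s,s,0)$. Then $A^+_\sigma=\{b=0,\ \dot w=0\}$, and all five properties hold.

Now suppose a system of depth $r\le n$ is given. We will choose universal constants in the order $\gamma,\alpha_2,\dots,\alpha_{n+2},\zeta,\beta,\theta_{r+1}$. Each is small in terms of $\theta_r$ and its predecessors.

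### Step 1. A negative direction

There is a continuous field $\nu$ along $y$, smooth on cells, such that
$$\nu\in TM_C\text{ along }C,\qquad Q(\nu)=-1,\qquad \|\nu\|=O(1).$$

Construct it by induction on $\dim C$. Extend $\nu$ from $\partial C$ to a section $\nu^++\nu^-$ of $A^+_C\oplus A^-_C$. In a thin collar of $\partial C$ it remains bounded and has $Q\le-1/2$. Cut $\nu^+$ off within this collar, which only decreases $Q$. By (3) and general position, a perturbation away from the collar makes $\nu^-$ nowhere zero. Now normalize. The bound on $\|\nu\|$ grows by a universal factor in each dimension.

There is also a map $Y:\Sigma_r\times[-t_0,t_0]\to\bigcup V_\sigma$, smooth over cells, with
$$Y(s,0)=y(s),\qquad \partial_tY(s,0)=\nu(s),\qquad Y(C\times[-t_0,t_0])\subset M_C.$$
To extend $Y$ from $\partial C$, write it there as $y+t\nu+t^2Y_2$, extend $Y_2$, and retract onto $M_C$.

### Step 2. Tents

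The space $L_C=A_C^+\oplus\mathbb R\nu$ is uniformly Lorentzian. Write its points as $v+t\nu$. The lower half of the light cone with vertex $h\nu$ is the graph
$$t=h-\rho(v),\qquad \rho(v)=\sqrt{Q(v)+\langle v,\nu\rangle^2}-\langle v,\nu\rangle .$$
The function $\rho$ is smooth away from $0$ and universally comparable to $\|v\|$. Fix a universal $\Lambda$ such that $\rho(v)\ge3$ when $\|v\|\ge\Lambda/2$.

A *tent* is specified by:

- a base point $s_0$, interior to a cell $C_0$ called its base cell;
- a scale $\varepsilon$ and a height $h\in[1,1+\gamma]$;
- a tilt $\xi\in A^-_{C_0}$ with $\|\xi\|\le\zeta$.

Its apex is a point $z\in M_{C_0}$ with
$$z-y(s_0)=\varepsilon\big(h(\nu+\xi)+o(1)\big).$$
Measure distances in $\Sigma_r$ near $s_0$ by $\|y(s)-y(s_0)\|$. The *domain* of the tent is the closed ball of radius $\Lambda\varepsilon$, and its *core* is the closed ball of radius $\gamma\varepsilon$.

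Rescale by $\varepsilon$ in any cell $C\ni s_0$. By (2), the function $\varepsilon^{-2}D(Y,z)$ is within $o(1)$, in $C^1$ on bounded sets, of
$$Q\big(v+t\nu-h(\nu+\xi)\big).$$
So on the domain minus the core, the equation $D(Y(s,t),z)=0$ has a unique solution $t=f(s)$ near the lower cone. It is smooth on cells. After rescaling it is within $O(\zeta)+o(1)$ of $h-\rho$ in $C^1$.

Extend $f$ continuously over the core with values $\varepsilon(1+O(\gamma))$, and put $f=-\infty$ outside the domain. A point is *covered* if some tent is positive there.

We add tents one at a time, in levels $d=0,\dots,n$. At the start of level $d$, all cells of smaller dimension are covered. The uncovered part of each $d$-cell is therefore a compact subset of its interior. Choose one scale $\varepsilon$ for this level, much smaller than all previous scales. Then repeatedly add a tent based at an uncovered point of a $d$-cell. The base points are separated by a universal multiple of $\varepsilon$, so the process terminates.

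For small scales and small $\gamma$ we have the following.

**(a)** The domain of a tent meets only cells that contain its base cell $C_0$. It meets $O(1)$ earlier domains, and their base cells are contained in $C_0$.

**(b)** On its core, a tent is strictly higher than all other tents.

In (a), the statements about cells hold because the uncovered parts and earlier domains are compact. The count holds because base points of one level are separated and there are at most $n+1$ levels.

For (b), tents of earlier levels are nonpositive at $s_0$, so they are at most $O(\gamma)\varepsilon$ on the core. Other tents of the same level are lower by a universal multiple of $\varepsilon$, by separation. Tents of later levels have negligible height.

It remains to specify the height and tilt of each tent.

### Step 3. The heights

Put $\alpha_1=1$. We choose the heights so that the following holds, whatever the tilts are.

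**(c)** Suppose $l\le n+2$ tents have the same value $t\ge0$ at a point $s$ outside their cores. Then the unit vectors from their apexes to $Y(s,t)$ have exterior product of norm at least $\alpha_l$.

Suppose we are adding a tent with base cell $C_0=C(\tau;J)$, and rescale by its $\varepsilon$. In a cell $C\supset C_0$, model each earlier tent that is nonnegative somewhere on the new domain as follows.

- A tent of the same level is modeled by $h_i-\rho(v-v_i)$. Its unit vector points along the generator of that cone.
- A tent of an earlier level is modeled by an affine function. Its unit vector is a constant null vector orthogonal to the graph.

The errors in values and unit vectors are $O(\zeta)+o(1)$. By (a), the points $v_i$ and the constant vectors can be taken in $L_{C_0}$, independently of $C$.

Arbitrarily many cells may contain $C_0$, but only $O(1)$ models occur. Indeed $C=C(\sigma;J')$ with $J'\subset J$, and $|J|\le2n$ by (S1). By (S4), $J'$ and $\dim\sigma$ determine $A_C^+$, up to $o(1)$ and an isometry of $T_\sigma$ fixing $T_\tau$.

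Assume $\alpha_l$ is known. Fix a model and $l$ earlier tents in it. Call a height $h$ *$\alpha$-bad* if there is a point $v$, with $\|v\|\le2\Lambda$ and at distance at least $\gamma/2$ from $0$ and from the centers $v_i$ of these tents, at which:

- the $l$ old functions and $h-\rho$ agree to within $\alpha$;
- the exterior product of the $l$ old unit vectors has norm at least $\alpha_l/2$;
- the exterior product of all $l+1$ unit vectors has norm at most $2\alpha$.

A $0$-bad height is a critical value of $t+\rho(v)$ on the transverse part of the intersection of the old graphs. By Sard's theorem, these heights have measure zero.

Badness is a closed condition in the model, $h$ and $\alpha$. So the measure of the $\alpha$-bad set is upper semicontinuous, and it decreases to zero with $\alpha$. The models range over a compact family, so this convergence is uniform.

Choose $\alpha_{l+1}$ so that the $\alpha_{l+1}$-bad heights, over all $O(1)$ models and $l$-tuples, have total measure less than $\gamma/(n+2)$. Some $h\in[1,1+\gamma]$ then avoids the bad sets for every $l\le n+1$. For $\zeta$ small in terms of the $\alpha_l$, this height preserves (c).

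The unit vectors in (c) lie within $O(\zeta)+o(1)$ of $L_C$, which has dimension at most $n+1$. So for small $\zeta$ the case $l=n+2$ never occurs.

### Step 4. The tilts

We choose the tilt of each tent so that the following holds.

**(d)** Let $C\supset C_0$ be principal with a flag, and let $I$ be the span of $u_{j_1},\dots,u_{j_r}$ at $s_0$. At each point of $C$ outside the core where $f\ge0$, the unit vector $u$ from the new apex to $Y(s,f(s))$ satisfies
$$\operatorname{dist}(x(u),x(I))\ge\beta.$$

Up to $o(1)$, the vector $u$ is a positive multiple of a null vector
$$e=v-(t\nu+\xi),\qquad v\in A_C^+,\quad \|v\|\le2\Lambda,\quad \gamma'\le t\le1, \tag{4}$$
where $\gamma'>0$ is universal.

First treat the $o(1)$ relations in (S2) and (S4) as exact. Then $I$ is isotropic and orthogonal to $A_C^+$, $A^-_{C_0}$ and $\nu$. Suppose that $C$ and $C_0$ have the same simplex $\tau$, of dimension $k$. In $\mathbb V_\tau$ put
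$$\widehat I=I+(U\cap I^\perp),\qquad W=\widehat I+A_C^+.$$
The isotropic space $\widehat I$ has codimension at most $k-r$ in $W$. By (3), the negative definite space $A^-_{C_0}$ has dimension $k-r+c$. Hence $A^-_{C_0}\not\subset W$.

There are $O(1)$ spaces $W$. Choose a small $\xi\in A^-_{C_0}$ outside all of them. Then
$$t\nu+\xi\notin W\qquad\text{for all }W\text{ and all }t\in[\gamma',1].$$
This is clear if $\nu\in W$, and it holds for small $\xi$ if $\nu\notin W$.

Suppose a null vector (4) had $x(e)=x(i)$ with $i\in I$. Then $e-i$ would be null, so Lemma 1(ii) would put it in $U\cap I^\perp$. Thus $e\in\widehat I$ and $t\nu+\xi\in W$, a contradiction.

If $C$ has a larger simplex $\sigma$, then $A_C^+=A^+_{C\cap\tau}\oplus H_{\tau\sigma}$. The relation $x(e)\in x(I)\subset T_\tau$ forces the $H_{\tau\sigma}$ component of $v$ to vanish. This reduces to the previous case.

Consequently
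$$\max_{\|\xi\|\le\zeta/2}\ \min\big(|Q(e)|+\operatorname{dist}(x(e),x(I))\big)>0,$$
where the minimum is over cells, flags and all $v,t$ in the ranges (4). This is a continuous function on a compact set of exact data, because only $O(1)$ models occur and $x$ is uniformly injective on $I$ by (S5). It therefore has a universal positive lower bound. This proves (d).

### Step 5. The new system

Let $Z_{r+1}$ index the tents. Put
$$f_*=\max_j f_j>0,\qquad R_j=\{f_j=f_*\},\qquad y_{\rm new}(s)=Y(s,f_*(s)).$$
Consider a point $s$ of a new cell $C'=C\cap\bigcap_{j\in J_{r+1}}R_j$. By (a), these new apexes lie in $M_C$. By (b), $s$ is outside their cores. By (c), their vectors $u_j$ are uniformly independent. They lie within $O(\zeta)+o(1)$ of null vectors $\bar u_j$ in the lower light cone of $L_C$.

*Properties (S1) and (S2).* By (2), the functions $D(Y,z_j)$, $j\in J_{r+1}$, have independent differentials on $C\times[-t_0,t_0]$ at $(s,f_*(s))$. Applying this to the smallest cell containing $s$ gives (S1).

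The old equations vanish on $Y(C\times[-t_0,t_0])$, so the old and new equations are jointly independent. A new $u_j$ is the direction of an arbitrarily short chord of $M_C$. It is therefore orthogonal to the old $u_i$ up to $o(1)$. The old $u_i$ have changed by $o(1)$. This gives (S2).

*Property (S3).* Two or more independent null vectors in a Lorentzian space span a Lorentzian subspace. So $L_C\cap\{\bar u_j\}^\perp$ is positive definite, uniformly by compactness. The orthogonal complement of $L_C$ in $TM_C$ lies in $A_C^-$. The spaces $A^+_{C'}$ and $A^-_{C'}$ are within $O(\zeta)+o(1)$ of these two spaces.

*Property (S4).* Suppose $s\in\tau$. Then the new $u_j$ lie in $\mathbb V_\tau$, which is orthogonal to $H_{\tau\sigma}$. Up to $o(1)$, we have $L_C=L_{C\cap\tau}\oplus H_{\tau\sigma}$ and $A^+_{C'}=L_C\cap\{u_j\}^\perp$. Uniform independence gives (S4).

*Property (S5).* Let $C'=C\cap R_i\cap R_j$ be principal, with a flag ending in $j$. Let $I$ be the span of the old flag vectors. Up to $o(1)$, the space $I+\mathbb Ru_j$ is isotropic and orthogonal to $A^+_{C'}$, so $Q\ge0$ on their sum.

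For exact data, suppose $x$ vanishes on a vector of this sum. Lemma 1(ii) shows that its $A^+_{C'}$ component is zero. Then (d) and the old (S5) show that the vector is zero. By compactness, the new determinant has absolute value bounded below by a universal constant.

By Lemma 1(i), we may compute its sign with $a$ in place of $x$. The $a$-determinant is bounded away from zero independently of $\zeta$, so we may replace $u_i,u_j$ by $\bar u_i,\bar u_j$.

The vector $\bar u_j$ and the space $L_C\cap\{\bar u_i,\bar u_j\}^\perp$ span the null hyperplane tangent to tent $j$. Move this hyperplane linearly along $\nu$ onto $A_C^+$. Since $Q$ is concave in the direction $\nu$, we have $Q\ge0$ on all intermediate hyperplanes and on their sums with $I$. So the $a$-determinant keeps its sign.

Finally, $\langle\bar u_i,\bar u_j\rangle<0$, because both vectors lie in the same half of the light cone. Moving along $\bar u_j$ therefore stays on tent $j$ and passes below tent $i$. So the projection of $\bar u_j$ to $A_C^+$ points out of $R_j$. The old (S5) and the boundary orientation convention show that the sign is positive.

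This proves Proposition 2. ∎

## 4. Proof of Theorem C

### Assembling the simplices

At each depth, consider integer chains generated by oriented components of cells. For a chain $C$ of depth $r$ and $j\in Z_{r+1}$, define a chain $\partial_jC$ of depth $r+1$ by
$$\partial(C\cap R_j)=(\partial C)\cap R_j+\partial_jC.$$
Each crease occurs twice with opposite orientations, and $\partial^2=0$. Hence
$$\sum_j\partial_jC=0,\qquad \partial\partial_jC=-\partial_j\partial C. \tag{5}$$

Define a simplicial chain $\mathcal S(C)$ on the abstract vertex set $\bigsqcup Z_l$ as follows. A point of a zero-dimensional cell of depth $r$ lies in exactly one $R_j$ with $j\in Z_{r+1}$. Send it to the vertex $j$. In positive dimension put
$$\mathcal S(C)=\sum_j j*\mathcal S(\partial_jC),$$
where $*$ denotes the cone.

Then $\partial\mathcal S=\mathcal S\partial$. For $\dim C=1$, this holds because the coefficients of $\partial(C\cap R_j)$ sum to zero. In higher dimensions it follows from (5) by induction:
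$$\partial\mathcal S(C)=\mathcal S\Big(\sum_j\partial_jC\Big)-\sum_jj*\mathcal S(\partial\partial_jC)=\mathcal S(\partial C).$$

Let $\sigma$ be an oriented $k$-simplex. Each term $\pm[j_1,\dots,j_{k+1}]$ of $\mathcal S(\sigma)$ comes from a signed point $s$ of a principal cell $C$ of depth $k$, with flag $(j_1,\dots,j_k)$. The last apex lies in $M_C$, arbitrarily close to $y(s)$.

So all $k+1$ apexes lie in $V_\sigma$ and are pairwise linked. The edges $z_{j_{k+1}}-z_{j_l}$ have directions $u_{j_l}+o(1)$. By (S5), the $x$-determinant of these directions has the sign of the term and is universally bounded away from zero.

In particular, $\|v\|=O(|x(v)|)$ on the span of these edges. By (1), there is a universal $\lambda_0<1$ such that, for $\lambda>\lambda_0$:

- both projections $p$ and $s$ send each term to a nondegenerate simplex of $\operatorname{aff}\sigma$, oriented according to its sign;
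- $|\dot s-\dot p|\le|\dot p|/4$ on each such simplex.

Fix such a $\lambda$, and fix $\eta$ small enough for all the preceding estimates.

### The simplices triangulate $P$

Let $\mathcal T_\sigma$ be the complex generated by the terms of $\mathcal S(\sigma)$, and let $\mathcal T=\bigcup\mathcal T_\sigma$. Let $\pi$ be the linear extension of either $p$ or $s$. We claim that $\pi:|\mathcal T|\to P$ is a homeomorphism.

By induction on dimension, the polyhedral chains $\pi_*\mathcal S(\sigma)$ and $\sigma$ have the same boundary. They are top-dimensional in $\operatorname{aff}\sigma$, so they are equal. All terms are positively oriented, so their images tile $\sigma$ with disjoint interiors. Terms belonging to different facets cannot cancel. Thus $\mathcal T_\tau\subset\mathcal T_\sigma$ for $\tau\subset\sigma$.

Let $o\in|\mathcal T_\sigma|$ lie in no $|\mathcal T_\tau|$ with $\tau\subsetneq\sigma$. The terms containing $o$ form a chain whose boundary misses $o$. Since $\pi$ is injective on each of them, the image of that boundary misses $\pi(o)$. Their images therefore cover a neighborhood of $\pi(o)$ in $\operatorname{aff}\sigma$.

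It follows that $\pi(o)$ is interior to $\sigma$ and lies in no other tile. So $o$ is its only preimage in $|\mathcal T_\sigma|$. This proves the claim.

### The origami map

The projection $p$ makes $\mathcal T$ a geodesic subdivision of $P$. The vertices of each simplex are pairwise linked. So $p(z_j)\mapsto q(z_j)$ extends uniquely to an isometry on each simplex. These isometries agree on common faces and define an origami map $\Phi:P\to X^N$.

The homeomorphism $\psi=s\circ p^{-1}$ of $P$ is $2$-bi-Lipschitz. Keep $F$ fixed and let the scales tend to zero. Then $\psi\to\mathrm{id}$ and $\Phi\to F$ uniformly. Moreover, on each small simplex,
$$d\Phi(\dot p)=dF(\dot s)+\dot w+\text{error},\qquad \dot w\in E, \tag{6}$$
where the error divided by $|\dot p|$ tends uniformly to zero. Indeed, (6) holds for the edge directions at the last vertex by Taylor's formula for $q$. Those directions are uniformly independent, so it holds for all directions there. Since $d\Phi$ is parallel on the simplex, it holds throughout.

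Fix $s_0\in P$. In normal coordinates at $F(s_0)$, let $\Pi$ be the orthogonal projection with kernel $E_{s_0}$. Near $s_0$ we have $|F(s)-F(s')|\ge\delta\,d(s,s')$ for some $\delta>0$.

By (6) and the normality of $E$, the map $\Pi\Phi-F\circ\psi$ is $\delta/4$-Lipschitz on a small ball about $s_0$. The radius of this ball does not depend on the scales, once they are small. The map $F\circ\psi$ has lower Lipschitz bound $\delta/2$ there. So $\Phi$ is injective on the ball.

By compactness, $\Phi$ is injective on all balls of some fixed radius. If $F$ is injective, uniform convergence then makes $\Phi$ injective. ∎

## 5. Almost isometric embeddings of polyhedra

This section constructs the candidates for Theorem B(2). Its notation is independent of Sections 2–4, and $e$ now denotes the Euclidean metric.

**Lemma 3.** *Let $Z\subset\mathbb R^m$ be compact and contained in finitely many hyperplanes and round spheres. Let $G$ be a Riemannian metric near $Z$, and let $0<\eta<1$. There is a diffeomorphism $\Psi$ of $\mathbb R^m$, smoothly isotopic to the identity, such that at every point of $Z$,*
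$$|\Psi|<\eta,\qquad (1-\eta)G<\Psi^*e<G.$$

*Proof.* Extend $G$ to be Euclidean at infinity. Start with a small homothety, so that $\Psi$ is *short*, meaning $\Psi^*e<G$. Every modification below is compactly supported, arbitrarily $C^0$-small, and made through local diffeomorphisms. These maps are proper, so they are diffeomorphisms.

Let $S$ be one of the hypersurfaces. Use tubular coordinates $(x,t)$ in which $\partial_t$ is the $G$-unit normal along $S$. Let $\chi:\mathbb R\to[0,1]$ be a bump function equal to $1$ near $0$. We use two moves that preserve shortness.

*Move 1: changing the normal derivative.* At a point of $S$, consider the possible values of $\partial_t\Psi$ that give a short linear map and lie on the current side of $d\Psi(TS)$. They form an open convex set containing all sufficiently small vectors on that side.

We can make any compactly supported change of $\partial_t\Psi$ within these sets, without changing $\Psi|_S$. Divide the linear homotopy into small increments $\Delta(x)$. For each increment add $\chi(t/\varepsilon)\,t\,\Delta(x)$, using a smaller $\varepsilon$ each time. As $\varepsilon\to0$, the resulting derivatives stay within $O(|\Delta|)$ of the homotopy. So they remain short and invertible.

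*Move 2: increasing the metric on $S$.* Let $a\ge0$ be compactly supported on $S$, with $d\varphi\ne0$ on its support. We can add $(a\,d\varphi)^2$ to the induced metric, with arbitrarily small error, provided the sum is less than $G|_S$.

By splitting the form into equal pieces, we may assume that $b=a|\nabla\varphi|$ is small, where the gradient is taken on $\Psi(S)$. By Move 1, make $\partial_t\Psi$ very small and perpendicular to $\Psi(S)$ near $\operatorname{supp}a$. Let $T=\nabla\varphi/|\nabla\varphi|^2$, and let $T'$ be a normal field of the same length.

Kuiper's corrugation [Ku, CDS] is a smooth map $\Gamma(b,\vartheta)\in\mathbb R^2$, periodic in $\vartheta$, with
$$\Gamma(0,\cdot)=0,\qquad (1+\partial_\vartheta\Gamma_1)^2+(\partial_\vartheta\Gamma_2)^2=1+b^2.$$
Add $\omega^{-1}(\Gamma_1T+\Gamma_2T')$ to $\Psi$, with $\Gamma$ evaluated at $(\chi(t/\varepsilon)b,\omega\varphi)$. Take $\varepsilon$ small and then $\omega$ large.

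Up to arbitrarily small errors, the tangential metric increases by $(\chi a\,d\varphi)^2$ and $\partial_t\Psi$ is unchanged. The derivative is short because $\partial_t\Psi$ is very small. It is invertible because $1+\partial_\vartheta\Gamma_1>0$.

Now treat the hypersurfaces one at a time. Choose a cutoff $\chi_S:S\to[0,1]$ equal to $1$ at the points of $Z\cap S$ where the required lower bound fails. Take its support disjoint from the part of $Z$ already treated. Along $S$ put
$$G_1=\Psi^*e+(1-\eta/2)\chi_S^2(G-\Psi^*e).$$
Then $G_1<G$, and $G_1>(1-\eta)G$ on $Z\cap S$.

By Nash's decomposition [Na], the added form restricted to $TS$ is a finite sum of forms $(a\,d\varphi)^2$. Move 2 makes the induced metric on $S$ arbitrarily close to $G_1|_S$. Move 1 then arranges $\Psi^*e(\partial_t,\cdot)=G_1(\partial_t,\cdot)$ along $S$. All changes occur near $\operatorname{supp}\chi_S$, so the part already treated is unaffected. ∎

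Let $P$ be a Euclidean polyhedron. Call a map $f:P\to\mathbb R^m$ *$\eta$-good* on a set if each point of the set has a neighborhood on which
$$(1-\eta)g\le f^*G\le(1+\eta)g$$
on every simplex. Here $G$ is a constant inner product, which may depend on the point but must come from one compact set of inner products.

A perturbation with sufficiently small Lipschitz constant leaves such a map $2\eta$-good. If an embedding is $\eta$-good everywhere, a partition of unity gives one Riemannian metric $G$ near its image that satisfies the same inequalities.

**Lemma 4.** *If a Euclidean polyhedron of dimension $n<m$ has a PL embedding in $\mathbb R^m$, then for every $\eta>0$ it has one that is $\eta$-good everywhere.*

*Proof.* We show by downward induction on $k$ that, for every $\eta$, some embedding $f$ is linear on a subdivision and $\eta$-good outside its $k$-skeleton. For $k=n-1$, any PL embedding works. We pass from $k$ to $k-1$, replacing $\eta$ by $O(\sqrt\eta)$.

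Let $\tau$ be a $k$-simplex. If it is maximal, $f$ is already good on its interior. Otherwise $P$ is modeled near its interior by $\mathbb R^k\times\operatorname{Cone}(L)$, where $L$ is the normal link. After an affine change in the target,
$$f(x,r\vartheta)=\big(x+rb(\vartheta),\ r\exp(\varrho(\vartheta))\,u(\vartheta)\big),$$
where $u:L\to\mathbb S^{m-k-1}$ is a piecewise smooth bi-Lipschitz embedding. By homogeneity and translation invariance, this model is $\eta$-good off the axis $r=0$.

*Deforming the model.* First scale $b$ to zero, and then scale $\varrho$ to zero. We check that the model remains good off the axis.

Work at a point with $r=1$, and write $\xi=(\dot x,\dot r)$. In suitable linear coordinates on the target tangent space, each intermediate derivative is
$$(\xi,\dot\vartheta)\longmapsto\big(\xi+M\beta(\dot\vartheta),\ du(\dot\vartheta)\big),\qquad \beta=(db-b\,d\varrho,\ d\varrho).$$
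Here $M=\operatorname{diag}(t,\dots,t,1)$ in the first deformation and $M=\operatorname{diag}(0,\dots,0,t)$ in the second, with $0\le t\le1$.

Complete the square in the form that witnesses goodness for $M=\mathrm{id}$:
$$G(\xi,v)=G_1(\xi+\ell v)+G_2(v).$$
Setting $\dot\vartheta=0$, minimizing over $\xi$, and setting $\xi=0$ give, respectively,
$$G_1=(1+O(\eta))|\cdot|^2,\qquad G_2(du\,\dot\vartheta)=(1+O(\eta))|\dot\vartheta|^2,\qquad |\beta+\ell\,du|=O(\sqrt\eta).$$
So $|\xi+M\ell v|^2+G_2(v)$ witnesses $O(\sqrt\eta)$-goodness for $M$. By continuity and compactness, finitely many such forms suffice.

We have reached the model $(x,ru(\vartheta))$. The forms $G_2$ patch to a Riemannian metric near $u(L)$ whose pullback is $(1+O(\eta))g_L$. Since $\dim L<m-k-1$, the set $u(L)$ misses a point and lies in finitely many great hyperspheres.

Apply Lemma 3 in stereographic coordinates from that point, normalized to be isometric at the origin. We get a smooth isotopy $\Psi_t$ for which $\Psi_1u$ is isometric up to $O(\eta)$. The models $(x,r\Psi_tu(\vartheta))$ remain good off the axis, since goodness is invariant under diffeomorphisms of the target. The last model is almost isometric, so it is good on the axis too.

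The whole path of models is continuous in the Lipschitz seminorm and uniformly bi-Lipschitz. Interpolate linearly over fine subdivisions of the link with bounded shapes. This gives homogeneous PL models $f=f_0,f_1,\dots,f_q$ such that:

- they are uniformly bi-Lipschitz and uniformly $O(\sqrt\eta)$-good off the axis;
- $f_q$ is $O(\sqrt\eta)$-good everywhere;
- the differences $\Delta_i=f_i-f_{i-1}$ are independent of $x$ and have Lipschitz constants as small as we wish.

*Inserting the models.* Let $m_\tau$ be the minimum of the barycentric coordinates at the vertices of $\tau$, and let $y_\tau$ be the sum of the other coordinates. For $K\ge1$ put
$$D_K=\max(0,m_\tau-Ky_\tau),\qquad O_K=\{D_K>0\}.$$
The open set $O_K$ contains the interior of $\tau$, and $\overline{O_{K+1}}\subset O_K\cup\partial\tau$. The sets $O_1$ of different $k$-simplices are disjoint.

Suppose the current embedding equals $f_{i-1}$ on $O_K$. Add $\Delta_i$, with each coordinate truncated to $[-\varepsilon D_{K+1},\varepsilon D_{K+1}]$. The result is PL.

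For small $\varepsilon$, it is a small Lipschitz perturbation of $f_{i-1}$ on $O_K$. So it is injective there and $O(\sqrt\eta)$-good off $\tau$. Near every point outside $O_K\cup\partial\tau$ it is unchanged, so errors do not accumulate.

If $z\in O_{K+1}$ and $z'\notin O_K$, their old images are at distance at least a fixed multiple of $D_{K+1}(z)$. For small $\varepsilon$ this exceeds the displacement. So the new map is an embedding. Since $|\Delta_i|$ is at most a constant times $y_\tau$, it equals $f_i$ on $O_{K'}$ for large $K'$.

After $q$ steps the embedding is also good on the interior of $\tau$. Do this for every $k$-simplex. ∎

## 6. Proofs of Theorems A and B

**Proof of Theorem A.** We use the Nash–Kuiper theorem ([Na, Ku]; see [Gr, §2.4.9] for Riemannian targets). It states that a strictly short smooth embedding or immersion of a closed Riemannian manifold, in positive codimension, is a uniform limit of $C^1$ isometric embeddings or immersions, respectively.

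Choose $\lambda\in(\lambda_0,1)$ so that the given map is still strictly short for $\lambda^2g$. Apply the Nash–Kuiper theorem to $\lambda^2g$, and approximate the result in $C^1$ by a smooth map $F$. With its normal bundle, $F$ is a candidate satisfying the hypothesis of Theorem C. It is injective if the original map was. Theorem C completes the proof. ∎

**Proof of Theorem B.** Fix $\lambda$ and $\eta$ as in Theorem C for the desired target dimension. Subdivide $P$ finely into simplices of bounded shape. Give each one the Euclidean metric with the same edge lengths as $\lambda^2g$. The resulting Euclidean polyhedral metric $g'$ is as close to $\lambda^2g$ as we wish.

*Part 2.* Lemma 4 gives a PL embedding $f:P\to\mathbb R^m$ and a metric $G$ near $f(P)$ with $f^*G$ arbitrarily close to $g'$. Apply Lemma 3 to $f(P)$. Then $\Psi\circ f$ is a bi-Lipschitz embedding, smooth on the simplices of a subdivision. Its image is arbitrarily small, and its induced metric is arbitrarily close to $g'$.

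Use normal coordinates to place it in a totally geodesic $X^m\subset X^{m+1}$. Let $E$ be the normal line of $X^m$. Theorem C gives the origami embedding.

*Part 1.* By the Zalgaller–Krat theorem, $(P,g')$ has an origami map to $\mathbb R^n$. Fold each coordinate of $\mathbb R^n$ in a fine zigzag to make the image tiny. Regard the result as a map to $\mathbb R^{2n}$, linear on a subdivision, and perturb its vertices slightly into general position.

The new map $f$ is almost isometric. Any $2n+1$ of its vertices are affinely independent. So $f$ is locally bi-Lipschitz and has only finitely many double points, each arising from the interiors of two disjoint $n$-simplices.

Choose a smooth $C^1$-small function $t$, supported in the interiors of the $n$-simplices, that separates these pairs of points. In normal coordinates, $F=(f,t)$ is an embedding in $X^{2n+1}$. Let $E$ be spanned by the component of $\partial/\partial x_{2n+1}$ normal to $F$. Near the $(n-1)$-skeleton this is the normal line of $X^{2n}$, so $F$ is a candidate. Theorem C applies. ∎
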